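\documentclass[a4paper]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{transversal_theorem}{Transversal Extension Theorem}
\newtheorem*{leaf_theorem}{Leaf Extension Theorem}
\newtheorem*{curve_theorem}{Invariant Curve Theorem}
\newtheorem*{converse_theorem}{Converse Theorem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rF}{\mathfrak{F}}
\newcommand{\Ball}{\overline{\bH^3}}
\newcommand{\Orb}{\overline{P}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

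\title{Quasigeodesic flows and the continuous extension property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Frankel proved that a complete transversal to a quasigeodesic flow on a closed hyperbolic 3-manifold extends continuously to a closed disc. We remove the assumption that the manifold is closed: the theorem holds for uniformly quasigeodesic flows on all hyperbolic 3-manifolds. When the volume is finite we also treat incomplete transversals, assuming only that they are uniformly transverse. It follows that every Reebless foliation transverse to a quasigeodesic flow on a closed hyperbolic 3-manifold has the continuous extension property. Fenley proved this for pseudo-Anosov flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
Let $M$ be a closed hyperbolic 3-manifold that fibers over the circle. By a theorem of Cannon and Thurston \cite{CT}, a lifted fiber $\bH^2 \hookrightarrow \bH^3$ extends continuously to the circle at infinity, where it becomes a sphere-filling curve. The fiber is transverse to a flow that is both quasigeodesic and pseudo-Anosov, and it meets every lifted orbit. The theorem has been generalized in two directions, each of which gives up one of these features.

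Frankel \cite{Frankel} gave up the pseudo-Anosov property. For any quasigeodesic flow on a closed hyperbolic 3-manifold, he showed that a plane meeting every lifted orbit once extends continuously to a closed disc. The boundary of this disc is Calegari's universal circle \cite{Calegari}, and it maps equivariantly onto $S^2_\infty$.

Fenley \cite{Fenley09} gave up the requirement that the plane meet every orbit. He showed that if a Reebless foliation is almost transverse to a quasigeodesic \emph{pseudo-Anosov} flow, then its lifted leaves extend continuously to their circles at infinity. See \cite{Fenley16, Fenley22} for applications, and \cite{FLT} for a recent treatment by Fenley, Landry and Taylor that uses Frankel's map. Frankel and Landry \cite{FL} have shown that a quasigeodesic flow can be straightened to a pseudo-Anosov one. Their theorem does not say that a foliation transverse to the first flow is almost transverse to the second, so it does not extend Fenley's theorem to general quasigeodesic flows.

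In this paper we give up both features at once. For planes that meet every orbit we also dispense with compactness, and indeed with the group. On noncompact manifolds, Cannon-Thurston maps have been constructed for surface groups by Bowditch and Mj \cite{Bowditch, Mj}, and for veering triangulations by Manning, Schleimer and Segerman \cite{MSS}. Uniformly quasigeodesic flows occur there as well: Hoffoss \cite{Hoffoss} constructed them on cusped fibered manifolds.

Our proofs use neither stable and unstable foliations nor the decompositions that replace them in \cite{Calegari, Frankel}. Following Mazurkiewicz, we measure the distance between two points of a plane by the diameters of the paths joining them. As in the Carath\'eodory-Torhorst theorem on Riemann maps, the plane extends continuously exactly when this metric is totally bounded. For a plane that meets every orbit, this is checked by projecting straight segments along the flow. For other planes we work, as Fenley does, with the shadow of the plane in the orbit space. The frontier of the shadow is controlled in the pseudo-Anosov case by the convergence of orbits in a stable leaf. Our substitute is a volume estimate: a compact family of orbits occupies bounded volume in each spherical shell of fixed thickness.

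\subsection{Statement of results}
Throughout, $M = \bH^3/\Gamma$ is a complete hyperbolic 3-manifold and a flow is a continuous $\bR$-action. A flow is \emph{uniformly quasigeodesic} if its lifted flowlines are all quasigeodesics with the same constants. When $M$ is closed, every quasigeodesic flow is uniformly quasigeodesic \cite[Lemma~3.10]{Calegari}.

A \emph{transversal} is a properly embedded plane $L \subset \bH^3$ that meets each lifted flowline at most once. It is \emph{complete} if it meets every flowline. It is \emph{uniform} if, for some $\kappa > 0$, every point at distance less than $\kappa$ from $L$ flows to $L$, forwards or backwards, in time at most $1/\kappa$. We say that a properly embedded plane $L$ has the \emph{extension property} if it has a compactification as a closed disc, with interior $L$, over which the inclusion extends to a continuous map into $\Ball = \bH^3 \cup S^2_\infty$.

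\begin{transversal_theorem}
Let $\rF$ be a uniformly quasigeodesic flow on a hyperbolic 3-manifold $M$, and let $L$ be a transversal. Suppose that either
\begin{enumerate}
	\item $L$ is complete, or
	\item $L$ is uniform and $M$ has finite volume.
\end{enumerate}
Then $L$ has the extension property.
\end{transversal_theorem}

Frankel's theorem is case (1) with $M$ closed. Neither of the two hypotheses in (2) can be omitted (Section~\ref{sec:Examples}).

A leaf of a Reebless foliation comes with its own compactification, since it is intrinsically a hyperbolic plane. The extension exists over this compactification too.

\begin{leaf_theorem}
Let $\cF$ be a Reebless foliation of a closed hyperbolic 3-manifold that is transverse to a quasigeodesic flow. Then the inclusion of each lifted leaf $L \cong \bH^2$ extends to a continuous map $\bH^2 \cup S^1_\infty \to \bH^3 \cup S^2_\infty$. In particular, the limit set of every leaf is locally connected.
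\end{leaf_theorem}

This contains Fenley's theorem, because a dynamic blow-up of a quasigeodesic flow is quasigeodesic.

For complete transversals the compactification is natural, and we obtain both of the extension theorems of \cite{Frankel} for arbitrary $M$. Write $P$ for the orbit space of the lifted flow, and $e^\pm: P \to S^2_\infty$ for the maps that record the endpoints of flowlines.

\begin{curve_theorem}
Let $\rF$ be a uniformly quasigeodesic flow on a hyperbolic 3-manifold $M = \bH^3/\Gamma$, with $\Gamma$ nonelementary. Then $P$ is the interior of a canonical closed disc $\Orb$ on which $\Gamma$ acts. The maps $e^\pm$ and all complete transversals $P \to \bH^3$ extend continuously to $\Orb$, and they all restrict to the same equivariant curve $\partial \Orb \to S^2_\infty$. The image of this curve contains the limit set of $\Gamma$. In particular, it is sphere-filling when $M$ has finite volume.
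\end{curve_theorem}

We will identify the exact condition on the flow under which all complete transversals extend over one compactification (Theorem~\ref{theorem:Null}). On a closed manifold the answer is as follows. Call a flow \emph{product-covered} if its lift is conjugate to the translation flow on $P \times \bR$, where $P$ is a plane.

\begin{converse_theorem}
A product-covered flow on a closed hyperbolic 3-manifold is quasigeodesic if and only if $P$ has a compactification as a closed disc over which all complete transversals extend continuously.
\end{converse_theorem}

This should be compared with Fenley and Mosher's characterization of quasigeodesic flows by their endpoint maps \cite{FM}.

\subsection{Future directions}
One would like to prove the Leaf Extension Theorem for every Reebless foliation of a closed hyperbolic 3-manifold, with no flow in the hypothesis; see \cite{Problems}. We do not achieve this. The argument of Section~\ref{sec:Leaves} reduces that problem to the total boundedness of the metric $d_L$ defined below, but our proof of total boundedness needs the flow. We also do not know whether a foliation transverse to a quasigeodesic flow must be almost transverse to a pseudo-Anosov flow.

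\section{Complete transversals and invariant curves}
\subsection{Quasigeodesic flows}
We use the unit ball model, with center $o$. Hyperbolic distance is denoted by $\rho$, and $B(x,r)$ is an open hyperbolic ball. The symbols $|x-y|$ and $\diam$ always refer to the Euclidean metric on $\Ball$. For fixed $r$, the diameter of $B(x,r)$ is at most a constant times $\exp(-\rho(o,x))$.

Let $\varphi_t$ be the lift of a flow $\rF$ to $\bH^3$, and let $\pi: \bH^3 \to P$ be the projection to its orbit space. To say that $\rF$ is uniformly quasigeodesic is to say that there is a constant $K$ with
\begin{equation} \label{eq:QG}
	|t|/K - K \leq \rho(x, \varphi_t x) \leq K|t| + K
\end{equation}
for all $x$ and $t$. By the Morse lemma \cite[Theorem~III.H.1.7]{BH}, there is then a constant $C$ such that each compact flow segment is at Hausdorff distance at most $C$ from the geodesic segment with the same ends.

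We call a product-covered flow \emph{null} if $\diam \pi^{-1}(p) \to 0$ as $p$ leaves compact subsets of $P$. The next lemma is well known for closed manifolds (\cite[Theorem~3.12 and Lemma~4.3]{Calegari}, \cite[Lemma~2.1]{Frankel}), and compactness plays no part in it.

\begin{lemma} \label{lemma:Basics}
A uniformly quasigeodesic flow is product-covered and null. The identification $P \times \bR \to \bH^3$ extends to a continuous map
\[ \Phi: P \times [-\infty, \infty] \to \Ball, \]
and $e^\pm = \Phi(\cdot, \pm\infty)$ take values in $S^2_\infty$.
\end{lemma}
\begin{proof}
By \eqref{eq:QG}, the $\bR$-action on $\bH^3$ is proper. A proper flow on a locally compact separable metric space is conjugate to the translation flow on a product $P \times \bR$ \cite{AD}, and a cross section of a flow on a 3-manifold is a surface \cite{Whitney}. Here $P$ is contractible, so it is a plane.

If a flow segment misses $B(o,R)$ then the corresponding geodesic segment misses $B(o, R-C)$. For large $R$, this geodesic segment and its $C$-neighborhood have small diameter. So for each $\epsilon > 0$ there is an $R$ such that all flow segments missing $B(o,R)$ have diameter less than $\epsilon$. The closure of $B(o,R)$ projects to a compact subset of $P$, so the flow is null. If $D \subset P$ is compact then $D \times [T, \infty)$ misses $B(o,R)$ for large $T$. Hence $\Phi(\cdot, t)$ converges uniformly on $D$ as $t \to \infty$, and the same holds as $t \to -\infty$.
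\end{proof}

From now on we write points of $\bH^3$ as pairs $(p,t)$ when convenient. By invariance of domain, complete transversals are the same as the images of continuous sections $\psi: P \to \bH^3$ of $\pi$.

\subsection{Compactifying planes}
Given a plane $S$ and a continuous map $f: S \to \Ball$, define a pseudometric on $S$ by
\[ d_f(p,q) = \inf \{ \diam f(\gamma) \mid \gamma \text{ is a path in $S$ from $p$ to $q$} \}. \]
When $f$ is the inclusion of a properly embedded plane $L \subset \bH^3$, we write $d_L$. This is a metric that induces the topology of $L$, and $|x-y| \leq d_L(x,y)$. Let $\widehat{L}$ be its completion. The inclusion extends to a 1-Lipschitz map $\iota: \widehat{L} \to \Ball$. Since $L$ is closed in $\bH^3$, the set $\partial L := \widehat{L} \setminus L$ is equal to $\iota^{-1}(S^2_\infty)$.

We will use two classical recognition theorems. A nondegenerate metric continuum that is separated by every pair of its points is a circle \cite[Theorem~2-28]{HY}. Next, let $J$ be a circle in a Peano continuum $X$, and say that an arc \emph{spans} $J$ if it meets $J$ exactly in its two endpoints. Suppose that some arc spans $J$, that every spanning arc separates $X$, and that no proper closed subset of a spanning arc separates $X$. Then Zippin's theorem \cite{Zippin} says that $X$ is a closed disc with boundary $J$.

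The following lemma belongs to the classical theory of prime ends in spirit; see \cite{Wildrick} for a quantitative relative.

\begin{lemma} \label{lemma:Disc}
Let $L \subset \bH^3$ be a properly embedded plane.
\begin{enumerate}
	\item If the inclusion extends continuously over a closed disc $X$ with interior $L$, then $d_L$ is totally bounded and the identity of $L$ extends to a continuous map $X \to \widehat{L}$.
	\item If $d_L$ is totally bounded and $L$ accumulates at more than one point of $S^2_\infty$, then $\widehat{L}$ is a closed disc with interior $L$.
\end{enumerate}
In particular, $L$ has the extension property if and only if $d_L$ is totally bounded.
\end{lemma}
\begin{proof}
For (1), identify $X$ with the unit disc and join points by straight segments. Since the extension is uniformly continuous, so is the identity map from the open unit disc to $(L, d_L)$. Both claims follow.

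For (2), note that $\widehat{L}$ is a continuum and that $\partial L$ is a closed subset with at least two points. Two points of $L$ at distance less than $r$ are joined by a path in $L$ that stays within distance $r$ of the first. So for $\xi \in \widehat{L}$ we have:
\begin{itemize}
	\item[($*$)] any two points of $L$ within distance $r$ of $\xi$ are joined by a path in $L$ that stays within distance $3r$ of $\xi$.
\end{itemize}
Taking closures, we see that every point has arbitrarily small connected neighborhoods. Thus $\widehat{L}$ is a Peano continuum.

Let $\xi, \eta \in \partial L$ be distinct. Applying ($*$) to consecutive terms of sequences that converge to $\xi$ and $\eta$, we obtain a path from $\xi$ to $\eta$ that otherwise lies in $L$. Its image contains an arc from $\xi$ to $\eta$.

Let $A$ be any arc from $\xi$ to $\eta$ whose interior $\ell$ lies in $L$. Then $\ell$ is a properly embedded line, so it divides $L$ into two closed half-planes $H_1$ and $H_2$. By ($*$), their closures in $\widehat{L}$ intersect only in $A$. Hence $A$ separates $\widehat{L}$. A proper closed subset $A'$ of $A$ omits a point of $\ell$, so $L \setminus A'$ is connected. This set is dense in $\widehat{L} \setminus A'$, so $A'$ does not separate $\widehat{L}$.

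The set $I_j = \overline{H_j} \cap \partial L$ is a continuum, because it is the decreasing intersection of the closures of the complements in $H_j$ of larger and larger half-discs. We have $I_1 \cup I_2 = \partial L$ and $I_1 \cap I_2 = \{\xi, \eta\}$. So $\partial L$ is a continuum separated by $\{\xi, \eta\}$. As $\xi$ and $\eta$ were arbitrary, $\partial L$ is a circle, and Zippin's theorem proves (2).

Finally, if $L$ accumulates at only one point of $S^2_\infty$ then the inclusion extends over any disc compactification.
\end{proof}

\subsection{Extending the endpoint maps}
A \emph{generalized section} is a continuous map $f: P \to \Ball$ such that each $f(p)$ lies in the closure of the flowline $\pi^{-1}(p)$. Examples include sections and endpoint maps. The next proposition takes the place of \cite[Lemma~2.2]{Frankel} and of the analysis of decomposition elements that follows it there.

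\begin{proposition} \label{prop:TotallyBounded}
If $f$ is a generalized section of a null flow, then $d_f$ is totally bounded.
\end{proposition}
\begin{proof}
Given $\epsilon > 0$, choose a compact disc $D \subset P$ such that the flowlines over the complement of its interior have diameter less than $\epsilon$. Since $f$ is continuous, $D$ is totally bounded for $d_f$.

Suppose that $p, q \notin D$ and $|f(p) - f(q)| < \epsilon$. Choose $x \in \pi^{-1}(p)$ and $y \in \pi^{-1}(q)$, so that $|x-y| < 3\epsilon$. The Euclidean segment from $x$ to $y$ projects to a path in $P$ from $p$ to $q$. Up to and including the first time that this path meets $D$, its flowlines have diameter less than $\epsilon$ and meet the segment, so $f$ stays within $4\epsilon$ of $x$. Therefore either $d_f(p,q) \leq 8\epsilon$ or $d_f(p,D) \leq 8\epsilon$.

Cover $\Ball$ by finitely many sets of diameter less than $\epsilon$. Their preimages under $f$ cut the set $\{p \mid d_f(p,D) > 8\epsilon\}$ into finitely many pieces of $d_f$-diameter at most $8\epsilon$. The rest of $P$ is within $8\epsilon$ of a totally bounded set.
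\end{proof}

With Lemmas~\ref{lemma:Basics} and~\ref{lemma:Disc}, this proves case (1) of the Transversal Extension Theorem.

For a null flow, let $\Lambda \subset S^2_\infty$ be the set of limits of sequences of flowlines $\pi^{-1}(p_n)$ with $p_n \to \infty$. This set is nonempty, closed and $\Gamma$-invariant. It is the accumulation set of every complete transversal.

\begin{theorem} \label{theorem:Null}
A product-covered flow on a hyperbolic 3-manifold is null if and only if $P$ has a compactification as a closed disc over which all sections extend continuously.

If the flow is null and $\Lambda$ is not a point, then there is a canonical such disc $\Orb$, and the action of $\Gamma$ extends to it. All generalized sections extend continuously to $\Orb$, and restrict to the same equivariant surjection $e: \partial \Orb \to \Lambda$.
\end{theorem}
\begin{proof}
Suppose that the flow is null. If $\Lambda$ is a point then any disc compactification will do. Otherwise, fix a section $\psi$ and let $\Orb$ be the completion of $(P, d_\psi)$. By Proposition~\ref{prop:TotallyBounded} and Lemma~\ref{lemma:Disc}, this is a closed disc and $\psi$ extends over it. Let $e$ be the restriction to the boundary. If $f$ is a generalized section then $|f(p) - \psi(p)| \to 0$ as $p \to \infty$, so $f$ also extends continuously by $e$.

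In particular any other section $\psi'$ extends over $\Orb$. By Lemma~\ref{lemma:Disc}(1), the identity of $P$ extends to a map from $\Orb$ to the completion of $(P, d_{\psi'})$. Exchanging $\psi$ and $\psi'$ shows that this map is a homeomorphism. So $\Orb$ does not depend on $\psi$. An element $g \in \Gamma$ is bi-Lipschitz on $\Ball$, so it induces a bi-Lipschitz map from $(P, d_\psi)$ to $(P, d_{g \psi g^{-1}})$. Hence $g$ extends to a homeomorphism of $\Orb$. Passing to the boundary in the identity $(g \psi g^{-1}) \circ g = g \circ \psi$ gives $e \circ g = g \circ e$.

Now suppose that the flow is not null, and let $X$ be a disc compactification of $P$. There are distinct points $p_n \in P$ converging to a point of $\partial X$, and points $x_n, y_n \in \pi^{-1}(p_n)$, such that $(x_n)$ and $(y_n)$ have different limits in $\Ball$. The set $\{p_n\}$ is closed and discrete in $P$, so some section passes through $x_n$ for all even $n$ and through $y_n$ for all odd $n$. This section does not extend over $X$.
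\end{proof}

If $\Gamma$ is nonelementary then $\Lambda$ contains its limit set, which is infinite. So the Invariant Curve Theorem follows from Lemma~\ref{lemma:Basics} and Theorem~\ref{theorem:Null}.

\begin{remark}
When $M$ is closed, Frankel's end compactification maps onto $\Orb$ by Lemma~\ref{lemma:Disc}(1). An arc of the universal circle on which his curve is constant is collapsed, since nearby paths in $P$ have small image. Point preimages are connected, being decreasing intersections of closures of connected subsets of $P$. So $\partial \Orb$ is the universal circle with the arcs of constancy collapsed; compare \cite[Section~4]{Frankel18}.
\end{remark}

\subsection{The converse}
By Lemma~\ref{lemma:Basics} and Theorem~\ref{theorem:Null}, the Converse Theorem amounts to the following.

\begin{proposition}
A null flow on a closed hyperbolic 3-manifold is quasigeodesic.
\end{proposition}
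\begin{proof}
Choose $R_0$ so that the translates of $B(o,R_0)$ cover $\bH^3$. There is a $c > 0$ such that $|x-y| \geq c$ whenever the geodesic segment $[x,y]$ meets $B(o,R_0)$ and $x, y \notin B(o,R_0+1)$. The flowlines of diameter at least $c$ lie over a compact subset of $P$, so they all meet some ball $B(o,R_1)$, where we may take $R_1 > R_0 + 1$.

Let $x$ and $y = \varphi_t x$ lie on a flowline, and let $m \in [x,y]$. After translating $m$ into $B(o,R_0)$, we see that the flowline passes within $R = R_0 + R_1$ of $m$. Since the flow is product-covered and $M$ is compact, there is a $T$ such that $\rho(z, \varphi_s z) \leq 2R+1$ implies $|s| \leq T$. Cut $[x,y]$ into at most $\rho(x,y) + 1$ pieces of length at most $1$, and move each division point to a point of the flowline within distance $R$. This gives $|t| \leq T(\rho(x,y)+1)$. The upper bound in \eqref{eq:QG} holds for any flow on a closed manifold.
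\end{proof}

\section{Incomplete transversals}
Fix a uniformly quasigeodesic flow on $M$, and identify $P$ with $\bR^2$.

\subsection{Shadows} \label{sec:Shadows}
Let $L$ be a transversal. By invariance of domain, $\pi$ maps $L$ homeomorphically onto an open set $\Omega \subset P$, the \emph{shadow} of $L$. Thus $L$ is the graph of a continuous function $\tau: \Omega \to \bR$.

By Alexander duality, $\bH^3 \setminus L$ has two components. Each of them meets the neighborhood $\pi^{-1}(\Omega)$ of $L$. So one component, $W^-$, contains the connected set $\{(p,t) \mid p \in \Omega,\ t < \tau(p)\}$, and the other, $W^+$, contains $\{(p,t) \mid p \in \Omega,\ t > \tau(p)\}$. For $p \notin \Omega$, set $\tau(p) = +\infty$ if the flowline $\pi^{-1}(p)$ lies in $W^-$, and $\tau(p) = -\infty$ if it lies in $W^+$. For each $T \in \bR$, the sets
\[ \{\tau > T\} = \{p \mid (p,T) \in W^-\} \quad \text{and} \quad \{\tau < T\} = \{p \mid (p,T) \in W^+\} \]
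are open, so $\tau: P \to [-\infty, \infty]$ is continuous. By Lemma~\ref{lemma:Basics},
\[ f(p) = \Phi(p, \tau(p)) \]
is a generalized section. Its restriction to $\Omega$ is the inverse of $\pi|_L$.

We know that $d_f$ is totally bounded. The difficulty is that a path in $P$ with small image under $f$ may leave $\Omega$. We will reroute such a path along the frontier of $\Omega$.

Until Section~\ref{sec:Examples}, assume that $M$ has finite volume and that $L$ is uniform, with constant $\kappa \leq 1$. For $y \in L$ set
\[ U(y) = \pi(B(y,\kappa)). \]
This is a connected subset of $\Omega$. By uniformity and \eqref{eq:QG},
\begin{equation} \label{eq:Plaque}
	f(U(y)) \subset B(y,b), \qquad \text{where } b = \kappa + K/\kappa + K.
\end{equation}

\subsection{The volume of a tube}
The flowlines over a compact subset of $P$ may spread apart exponentially fast. Nevertheless, they fill very little of $\bH^3$.

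\begin{lemma} \label{lemma:Volume}
For each compact set $D \subset P$, the volumes of the sets
\[ X_T = \{x \in \pi^{-1}(D) \mid T-2 \leq \rho(o,x) \leq T+2\} \]
are bounded independently of $T$.
\end{lemma}
\begin{proof}
Choose $R$ with $D \times \{0\} \subset B(o,R)$, and let $X_T^+$ be the part of $X_T$ in $D \times [0,\infty)$. Suppose that $x$ and $gx$ both lie in $X_T^+$, where $g \in \Gamma$. Flowing backwards from $x$ and $gx$, we reach points $a$ and $a'$ of $D \times \{0\}$. Then $ga$ and $a'$ both lie on the backward flowline of $gx$, and their distances from $gx$ are both within $R+2$ of $T$.

By the Morse lemma, one of these two points lies within $C$ of the geodesic segment from $gx$ to the other. Hence $\rho(ga, a') \leq 2R + 4 + 2C$, and
\[ \rho(go, o) \leq 4R + 4 + 2C. \]
The number $N$ of elements $g \in \Gamma$ that satisfy this inequality is finite and independent of $T$. So the covering map $\bH^3 \to M$ is at most $N$-to-one on $X_T^+$, and $\vol X_T^+ \leq N \vol M$. The same argument applies to the part of $X_T$ in $D \times (-\infty, 0]$.
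\end{proof}

Say that $y \in L$ is \emph{trapped} by $D$ if $U(y) \subset D$.

\begin{corollary} \label{corollary:Trapped}
Let $D \subset P$ be compact. The points $y \in L$ that are trapped by $D$ and satisfy $\rho(o,y) \geq T$ can be covered by countably many sets, the sum of whose diameters tends to $0$ as $T \to \infty$.
\end{corollary}
\begin{proof}
For each integer $n$, choose a maximal $2\kappa$-separated set of trapped points with $n \leq \rho(o,y) \leq n+1$. The $\kappa$-balls about these points are disjoint and contained in $X_n$. By Lemma~\ref{lemma:Volume}, their number is bounded independently of $n$. The concentric $2\kappa$-balls cover the trapped points in this shell, and each has diameter $O(\exp(-n))$. Now sum over $n \geq T-1$.
\end{proof}

\subsection{Paths near infinity}
The next lemma is the main step. In the pseudo-Anosov case, it reflects the fact that the frontier of a shadow runs along stable and unstable leaves, on which $e^+$ and $e^-$ respectively are constant.

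\begin{lemma} \label{lemma:SmallPaths}
For each compact set $D \subset P$ and each $\epsilon > 0$, there is a compact set $Q \subset L$ such that every path in $(L \setminus Q) \cap \pi^{-1}(D)$ has diameter less than $\epsilon$.
\end{lemma}
\begin{proof}
Suppose not. Then there are paths $\sigma_n$ in $L \cap \pi^{-1}(D)$ with $\rho(o, \sigma_n) \to \infty$, whose endpoints $x_n, y_n$ satisfy $|x_n - y_n| \geq \epsilon$. Pass to a subsequence for which $\rho(\sigma_n, \sigma_m) > b$ whenever $n \neq m$, and for which $\pi(x_n)$ and $\pi(y_n)$ converge to points $p$ and $q$ of $D$. Since $f$ is continuous, $|f(p) - f(q)| \geq \epsilon$.

Choose closed round discs $E_p$ and $E_q$, centered at $p$ and $q$, whose images under $f$ lie within $\epsilon/4$ of $f(p)$ and $f(q)$ respectively. These discs are disjoint. Let $D'$ be a closed round disc whose interior contains $D \cup E_p \cup E_q$. For large $n$, the path $\pi(\sigma_n)$ contains an arc $\alpha_n$ from $E_p$ to $E_q$ whose interior misses both discs. These arcs are pairwise disjoint, and $f(\alpha_n) \subset \sigma_n$.

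We first show that each $\alpha_n$ with $n$ large can be joined to the outside of $D'$. The 1-Lipschitz function $w \mapsto |w - f(p)|$ takes every value in $[\epsilon/3, 2\epsilon/3]$ on $f(\alpha_n)$. By Corollary~\ref{corollary:Trapped}, the values that it takes at points of $\sigma_n$ trapped by $D'$ form a set whose outer measure tends to $0$. So for large $n$ there is a point $w_n \in f(\alpha_n)$ with
\[ \epsilon/3 \leq |w_n - f(p)| \leq 2\epsilon/3 \quad \text{and} \quad U(w_n) \not\subset D'. \]
The point $w_n$ is at Euclidean distance at least $\epsilon/12$ from $f(E_p) \cup f(E_q)$. By \eqref{eq:Plaque}, $f(U(w_n))$ lies in $B(w_n, b)$. This ball misses $\sigma_m$ for $m \neq n$, and has diameter less than $\epsilon/12$ when $n$ is large. Thus $U(w_n)$ is a connected set that meets the interior of $\alpha_n$, leaves $D'$, and misses $E_p$, $E_q$, and every $\alpha_m$ with $m \neq n$.

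Now take three of these arcs and extend them to $p$ and $q$ along radii of $E_p$ and $E_q$. The result is a theta curve in $D'$. One of its three edges, say the one containing $\alpha_n$, has its interior inside the simple closed curve formed by the other two. The set $U(w_n)$ misses this closed curve, so it lies inside it, and hence in $D'$. This is a contradiction.
\end{proof}

\subsection{Extending uniform transversals}
We can now reroute paths.

\begin{proposition} \label{prop:Reroute}
For all $p, q \in \Omega$ we have $d_L(f(p), f(q)) \leq d_f(p,q)$.
\end{proposition}
\begin{proof}
Since $f$ is continuous, $d_f$ can be computed using polygonal paths. Let $\gamma$ be a polygonal path in $P$ from $p$ to $q$, and let $\epsilon > 0$. Choose a polygonal path $\alpha$ in $\Omega$ from $p$ to $q$, and a closed square $D$ containing $\alpha \cup \gamma$. Let $Q$ be given by Lemma~\ref{lemma:SmallPaths} for $D$ and $\epsilon$. Let $E \subset \Omega$ be a finite union of closed squares whose interior contains $\alpha \cup \pi(Q)$.

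Triangulate $D$ so that $\alpha$, $\gamma$, $E \cap D$ and $(\Fr E) \cap D$ are subcomplexes, with $p$ and $q$ as vertices. We use simplicial chains mod $2$. The cycle $\alpha + \gamma$ is the boundary of a 2-chain $c$. Let $c'$ be the sum of the triangles of $c$ that lie in $E$, and set
\[ \beta = \alpha + \partial c'. \]
This chain is supported in $E$, and $\partial \beta = p + q$. Consider an edge of $E \cap D$ that is not contained in $\Fr E$. The adjacent triangles all lie in $E$, so the edge has the same coefficient in $\partial c'$ as in $\partial c$. It therefore has the same coefficient in $\beta$ as in $\gamma$.

It follows that $p$ and $q$ are joined by an edge path $\gamma'$ in $E$, each of whose edges lies in $\gamma$ or in $(\Fr E) \cap D$. A maximal subpath of $\gamma'$ with no edge in $\gamma$ begins at a point of $\gamma$. Its image under $f$ is a path in $(L \setminus Q) \cap \pi^{-1}(D)$, so has diameter less than $\epsilon$. Thus $f(\gamma')$ is a path in $L$ from $f(p)$ to $f(q)$, and
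\[ \diam f(\gamma') \leq \diam f(\gamma) + 2\epsilon. \qedhere \]
\end{proof}

By Propositions~\ref{prop:TotallyBounded} and~\ref{prop:Reroute}, $d_L$ is totally bounded. So $L$ has the extension property by Lemma~\ref{lemma:Disc}. This completes the proof of the Transversal Extension Theorem.

\subsection{Two examples} \label{sec:Examples}
Case (2) of the theorem needs both of its hypotheses.

\begin{example}[Infinite volume]
Take $M = \bH^3$ in the upper half-space model, with the unit speed vertical flow. Let $\Omega \subset \bR^2$ be a bounded simply connected domain whose frontier is not locally connected, and let $L$ be the graph of the height function $\dist(\cdot, \Fr \Omega)$ over $\Omega$. This function is positive and 1-Lipschitz, so $L$ is a uniform transversal. It accumulates exactly on $\Fr \Omega$, which is not a continuous image of a circle.
\end{example}

\begin{example}[Nonuniform transversals]
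Take any quasigeodesic flow on a closed hyperbolic 3-manifold. Since $e^+$ is equivariant it is not constant, so we can choose coordinates on $P$ with $e^+(0,0) \neq e^+(1,0)$. Let
\[ \Omega = \big((-1,2) \times (0,1)\big) \setminus \bigcup_{n \geq 2} [0,2) \times \{1/n\}, \]
and let $L$ be the graph of $\tau = 1/\dist(\cdot, \Fr \Omega)$. This is a transversal. Choose $p_n \in \{1\} \times (\frac{1}{n+1}, \frac{1}{n})$. A path in $\Omega$ from $p_n$ to any other $p_m$ must cross $\{0\} \times (\frac{1}{n+1}, \frac{1}{n})$. For large $n$ the map $f$ is close to $e^+(0,0)$ on this segment, whereas $f(p_n)$ is close to $e^+(1,0)$. So $d_L$ is not totally bounded, and $L$ does not have the extension property.
\end{example}

\section{Leaves of foliations} \label{sec:Leaves}
It remains to compare the disc $\widehat{L}$ with the intrinsic compactification of a leaf. No flow is needed for this. We use a version of the length-area method from the theory of conformal maps.

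\begin{proposition} \label{prop:Intrinsic}
Let $j: \bH^2 \to \bH^3$ be a proper Lipschitz embedding with image $L$. Suppose that for some constant $A$ and all $R \geq 0$, the set $j^{-1}(B(o,R))$ has area at most $A \exp(2R)$. If $d_L$ is totally bounded, then $j$ extends continuously to $\bH^2 \cup S^1_\infty$.
\end{proposition}
\begin{proof}
Set $h(y) = \exp(-\rho(o, j(y)))$. The area bound implies that $h \in L^3(\bH^2)$, and properness implies that $h(y) \to 0$ as $y \to \infty$. The Euclidean length of the image of a curve under $j$ is at most a constant times the integral of $h$ along the curve.

Use polar coordinates $(t,\theta)$ centered at a point $x \in \bH^2$, so that the area element is $\sinh t \, dt \, d\theta$. By H\"older's inequality,
\[ \int_0^{2\pi} \!\! \int_T^\infty h \, dt \, d\theta \leq \|h\|_3 \left( 2\pi \int_T^\infty (\sinh t)^{-1/2} \, dt \right)^{2/3}. \]
The right side is independent of $x$ and tends to $0$ as $T \to \infty$. For fixed $T$, the integral over $t \leq T$ tends to $0$ as $x \to \infty$. So the average Euclidean length of the images of the geodesic rays from $x$ tends to $0$ as $x \to \infty$.

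Fix $\xi \in S^1_\infty$, and let $x_n \to \xi$ along a geodesic ray from a point $x_0$. On each side of this ray, we can choose a ray from $x_n$ that makes an angle in $[\pi/4, \pi/2]$ with the direction of $\xi$, in such a way that the lengths of the images tend to $0$. The union $\ell_n$ of the two chosen rays bounds a sector $H_n$ whose closure in $\bH^2 \cup S^1_\infty$ is a neighborhood of $\xi$. These sectors leave every compact set. It suffices to show that $\diam j(H_n) \to 0$, for then $j$ has a limit at every point of $S^1_\infty$, and these limits define a continuous extension.

If $L$ accumulates at a single point of $S^2_\infty$ there is nothing more to prove. Otherwise, Lemma~\ref{lemma:Disc} lets us identify $\widehat{L}$ with the closed unit disc. The $d_L$-diameter of $j(\ell_n)$ tends to $0$. So in the unit disc, $j(\ell_n)$ lies in a round disc $V_n$ centered on the boundary circle, with radius tending to $0$. For large $n$ the set $L \setminus V_n$ is connected, contains $j(x_0)$, and misses $j(\ell_n)$. It therefore misses $j(H_n)$, and so $j(H_n) \subset V_n$. Since $\iota: \widehat{L} \to \Ball$ is uniformly continuous, $\diam j(H_n) \to 0$.
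\end{proof}

Now let $\cF$ be a Reebless foliation of a closed hyperbolic 3-manifold $M$. As usual we take the leaves to be smooth, with derivatives that vary continuously in $M$. The lifted leaves are properly embedded planes, by the work of Novikov. By Candel's theorem \cite{Candel}, there is a continuous leafwise Riemannian metric in which every leaf has curvature $-1$. See \cite[Chapters~4 and~7]{Book} for both facts. Since $M$ is compact, Candel's metric is comparable to the induced one. So each lifted leaf is the image of a proper Lipschitz embedding $j: \bH^2 \to \bH^3$.

We say that a flow is \emph{transverse} to $\cF$ if $M$ is covered by the interiors of finitely many boxes $D^2 \times [0,1]$, in which the horizontal discs lie in leaves and the vertical segments lie in flowlines.

\begin{proof}[Proof of the Leaf Extension Theorem]
Let $L$ be a lifted leaf. It separates $\bH^3$ into two components, and at each point of $L$ the flow crosses from one to the other. The direction of crossing is locally constant on $L$, hence constant. So no flowline meets $L$ twice, and $L$ is a transversal.

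The lifted boxes have a positive Lebesgue number, so any point sufficiently close to $L$ lies in a box that meets $L$. Such a box contains a horizontal disc of $L$, which the point reaches by flowing along a vertical segment. The time that this takes is bounded, by \eqref{eq:QG}. Thus $L$ is uniform. By the Transversal Extension Theorem and Lemma~\ref{lemma:Disc}, $d_L$ is totally bounded.

Since $L$ is a transversal, it meets each lifted box in at most one horizontal disc. These discs have uniformly bounded area, and $O(\exp(2R))$ lifted boxes meet $B(o,R)$. So Proposition~\ref{prop:Intrinsic} applies, and the inclusion of $L$ extends continuously to its circle at infinity. The limit set of $L$ is the image of this circle, so it is locally connected.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} H. A. Antosiewicz and J. Dugundji, \emph{Parallelizable flows and Lyapunov's second method}, Ann. of Math. 73 (1961), 543--555.

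\bibitem{Bowditch} B. H. Bowditch, \emph{The Cannon-Thurston map for punctured-surface groups}, Math. Z. 255 (2007), 35--76.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Problems} D. Calegari, \emph{Problems in foliations and laminations of 3-manifolds}, Proc. Sympos. Pure Math. 71, Amer. Math. Soc., 2003.

\bibitem{Calegari} D. Calegari, \emph{Universal circles for quasigeodesic flows}, Geom. Topol. 10 (2006), 2271--2298.

\bibitem{Book} D. Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.

\bibitem{Candel} A. Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 489--516.

\bibitem{CT} J. W. Cannon and W. P. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. 11 (2007), 1315--1355.

\bibitem{Fenley09} S. R. Fenley, \emph{Geometry of foliations and flows I: Almost transverse pseudo-Anosov flows and asymptotic behavior of foliations}, J. Differential Geom. 81 (2009), 1--89.

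\bibitem{Fenley16} S. R. Fenley, \emph{Quasigeodesic pseudo-Anosov flows in hyperbolic 3-manifolds and connections with large scale geometry}, Adv. Math. 303 (2016), 192--278.

\bibitem{Fenley22} S. R. Fenley, \emph{Non R-covered Anosov flows in hyperbolic 3-manifolds are quasigeodesic}, arXiv:2210.09238.

\bibitem{FLT} S. R. Fenley, M. P. Landry and S. J. Taylor, \emph{Simultaneous universal circles and continuous extension}, arXiv:2607.05703.

\bibitem{FM} S. R. Fenley and L. Mosher, \emph{Quasigeodesic flows in hyperbolic 3-manifolds}, Topology 40 (2001), 503--537.

\bibitem{Frankel} S. Frankel, \emph{Quasigeodesic flows and sphere-filling curves}, Geom. Topol. 19 (2015), 1249--1262. Numbering refers to arXiv:1210.7050.

\bibitem{Frankel18} S. Frankel, \emph{Coarse hyperbolicity and closed orbits for quasigeodesic flows}, Ann. of Math. 188 (2018), 1--48.

\bibitem{FL} S. Frankel and M. Landry, \emph{From quasigeodesic to pseudo-Anosov flows}, arXiv:2510.02217.

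\bibitem{HY} J. G. Hocking and G. S. Young, \emph{Topology}, Addison-Wesley, 1961.

\bibitem{Hoffoss} D. Hoffoss, \emph{Suspension flows are quasigeodesic}, J. Differential Geom. 76 (2007), 215--248.

\bibitem{MSS} J. F. Manning, S. Schleimer and H. Segerman, \emph{From veering triangulations to convergence actions and back again}, arXiv:2609.14598.

\bibitem{Mj} M. Mj, \emph{Cannon-Thurston maps for surface groups}, Ann. of Math. 179 (2014), 1--80.

\bibitem{Whitney} H. Whitney, \emph{Cross-sections of curves in 3-space}, Duke Math. J. 4 (1938), 222--226.

\bibitem{Wildrick} K. Wildrick, \emph{Quasisymmetric parameterizations of two-dimensional metric planes}, arXiv:math/0610863.

\bibitem{Zippin} L. Zippin, \emph{A characterisation of the closed 2-cell}, Amer. J. Math. 55 (1933), 207--217.

\end{thebibliography}

\end{document}
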